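\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{procedure}{Procedure}
\newcommand{\eps}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\qs}{\textbf{qs}}
\title{Exact packings of spanning subgraphs\\ in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a $\Delta$-regular graph on $n$ vertices with bounded bandwidth, and let $m_2(F)$ be its $2$-density. We prove that if $n^{-1/m_2(F)+\eps}\le p\le n^{-\eps}$, then with high probability $G_{n,p}$ contains $\lfloor\delta(G_{n,p})/\Delta\rfloor$ edge disjoint copies of $F$. In the same range, a random regular graph whose degree is divisible by $\Delta$ decomposes into copies of $F$. The exponent is best possible for powers of Hamilton cycles and for clique factors. For an arbitrary $\Delta$-regular $F$ the same conclusions hold from $p=n^{-1/\Delta+\eps}$. Absorbers of bounded size need not exist at these densities. We show instead that a random partial packing is itself an absorber.
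\end{abstract}

\section{Introduction}
Frieze and Krivelevich \cite{FK}, Frieze, Krivelevich and Loh \cite{FKL} and Bal and Frieze \cite{BF} showed that almost all edges of a random or pseudo-random hypergraph can be packed into Hamilton cycles whose consecutive edges overlap. These packings leave edges uncovered, and they need densities well above the threshold for one cycle. One would like to know whether such structures can be packed \emph{exactly}, at the lowest density at which this is conceivable.

For ordinary Hamilton cycles they can. Following Bollob\'as and Frieze \cite{BoF}, the papers \cite{KKO,KS,KO} completed the proof that $G_{n,p}$ \whp\ contains $\lfloor\delta/2\rfloor$ edge disjoint Hamilton cycles, where $\delta$ is the minimum degree. Kim and Wormald \cite{KW} found Hamilton decompositions of random regular graphs. For richer structures there are exact results in dense hosts, including resolvable designs \cite{Ke}, the Oberwolfach problem \cite{GJKKO}, and Hamilton decompositions of complete hypergraphs \cite{LPS,Ba}. In sparse hosts, Ehard and Joos \cite{EJ} obtained approximate decompositions into bounded degree spanning subgraphs for $p\ge n^{-c}$, where $c$ is a small constant. Delcourt, Kelly and Postle \cite{DKP} obtained essentially optimal packings of single cliques in $G_{n,p}$, from $p=n^{-1/3+\eps}$ in the case of triangles.

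We answer the question for graphs, up to a factor $n^\eps$ in the density. The graph counterpart of a tight Hamilton cycle is the $k$th power of a Hamilton cycle, in which any $k+1$ consecutive vertices form a clique. Our results cover the following larger class. Write $m_2(F)$ for the maximum of $(e(J)-1)/(v(J)-2)$ over subgraphs $J\subseteq F$ with $v(J)\ge3$.

\begin{defn}\label{layered}
A graph $F$ is \emph{$(b,m)$-layered} if $m_2(F)\le m$ and $V(F)$ can be partitioned into \emph{blocks} of size at most $b$, arranged in at most $b$ ordered \emph{layers}, so that:
\begin{enumerate}[{\bf (i)}]
\item No edge joins two different blocks of the same layer.
\item Let $R(U)$ be the set of neighbors of a block $U$ in earlier layers, called its \emph{roots}. Then $e(U')+e(U',R(U))\le m|U'|$ for all $U'\subseteq U$.
\end{enumerate}
\end{defn}

A graph of bounded bandwidth is $(O(1),m)$-layered whenever $m$ exceeds $m_2(F)$ by a positive constant (Lemma \ref{band}). Every $\Delta$-regular graph with $\Delta\ge2$ is $(\Delta+1,\Delta)$-layered: take single vertices as blocks and a proper coloring as the layers.

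Our main theorem is the following.\footnote{An event holds \emph{quite surely} (\qs) if it fails with probability $n^{-\omega(1)}$, and \whp\ if it fails with probability $o(1)$.}

\begin{thm}\label{main}
Fix $\Delta\ge2$, $b$, $m$ and $\eps>0$. Let $F$ be a $\Delta$-regular $(b,m)$-layered graph on $n$ vertices, and suppose that
\[n^{-1/m+\eps}\le p\le n^{-\eps}.\]
Then \qs\ $G_{n,p}$ has the following property. Every $d$-regular graph on $[n]$ that contains $G_{n,p}$, where $\Delta\mid d$ and $d\le(1+n^{-\eps})np$, decomposes into copies of $F$.
\end{thm}

\begin{thm}\label{cor}
Under the same hypotheses, the following hold \whp.
\begin{enumerate}[{\bf (a)}]
\item $G_{n,p}$ contains $\lfloor\delta(G_{n,p})/\Delta\rfloor$ edge disjoint copies of $F$.
\item If $d=np$ is a multiple of $\Delta$, then the random $d$-regular graph on $[n]$ decomposes into copies of $F$.
\end{enumerate}
\end{thm}

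For $k$th powers of Hamilton cycles this gives optimal packings from $p=n^{-1/k+\eps}$, while for $k\ge2$ the threshold for a single copy is $n^{-1/k}$ \cite{Ri1,KNP}. For $K_k$-factors with $k\ge3$ it gives resolvable decompositions from $p=n^{-2/(k+1)+\eps}$, while for $p=o(n^{-2/(k+1)})$ most edges lie in no $K_k$. So both exponents are best possible. We do not expect the exponent $1/\Delta$ for general $F$ to be best possible, and we do not treat $p>n^{-\eps}$ or hypergraph hosts.

The usual absorbing method cannot reach these densities. A graph with two $K_k$-decompositions that share no clique has minimum degree at least $2(k-1)$. For $k\ge4$, small $\eps$ and $p=n^{-2/(k+1)+\eps}$, no such graph of bounded size appears in $G_{n,p}$.

\section{Proof overview and organization}
We fix $d\ge np/2$ and put $t=d/\Delta=\Theta(np)$, so that $t=\Omega(n^\eps)$. We want one copy of $F$ for each \emph{color} $c\in[t]$. Let $\kappa>0$ be sufficiently small in terms of $\Delta,b,m,\eps$, and put
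\[\theta=n^{-\kappa},\qquad \eta=\theta^{3/2}.\]

We first choose the parts of $F$ that the absorber will re-embed. Two blocks are \emph{adjacent} if an edge joins them, and distances between blocks are measured in this bounded degree graph. The \emph{ancestors} of a block are the blocks containing its roots, together with their ancestors. A \emph{sink} is a block with no neighbor in a later layer. We may assume that every sink has a root. Otherwise, move one of its vertices to a new first layer; condition (ii) survives because $m_2(F)\le m$.

Every block is a sink or an ancestor of one, so there are $\Omega(n)$ sinks. Choose $\Omega(n)$ sinks, pairwise at distance more than $20b$, each of which induces together with its ancestors a copy of the same graph $F_0$, with the sink corresponding to the same set $U_0\subseteq V(F_0)$. Call these copies of $F_0$ \emph{cells}. Let $R_0$ be the root set of $U_0$, and let $H$ be the graph formed by the edges of $F_0$ that meet $U_0$.

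\begin{defn}
A \emph{piece} is a pair $P=(c,\phi)$ with $c\in[t]$ and $\phi:V(F_0)\to[n]$ injective. Its \emph{image} is the graph $\phi(F_0)$. Its \emph{elements} are the edges of $\phi(H)$, the \emph{slots} $(c,\phi(u))$ for $u\in U_0$, and the \emph{hole} $(c,\phi|_{R_0})$.
\end{defn}

Let $\cP$ be the set of pieces, let $\s(P)$ be the set of elements of $P$, and let $r=|\s(P)|$. We identify multisets of elements with integer vectors, write $|\cdot|$ for the $\ell^1$ norm, and extend $\s$ additively to families of pieces.

Colors and vertices are both called \emph{points}. The points of an element or piece are those occurring in it. Two distinct elements of a piece have at most one common point. Two pieces \emph{clash} if they have at least two common points. A multiset of elements or pieces is \emph{$(\alpha,w)$-light} if each vertex lies in at most $\alpha t$ members, each color in at most $\alpha n$, and each pair of points in at most $w$.

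A vector is \emph{balanced} if, counting with coefficients:
\begin{itemize}
\item each color has $|U_0|$ times as many slots as holes;
\item the number of edges at each vertex $v$ is $\Delta$ times the number of slots at $v$, plus the sum of $d_H(\phi^{-1}(v))$ over the holes $(c,\phi|_{R_0})$ containing $v$.
\end{itemize}
Every $\s(P)$ is balanced. Most of the paper is devoted to the following lemma.

\begin{lemma}\label{key}
There are $\theta'=\Theta(\theta)$ and $p_0=\theta p(\log n)^{\Theta(1)}$ for which the following hold \qs.
\begin{enumerate}[{\bf (a)}]
\item $G_0=G_{n,p_0}$ contains the images of a clash-free family $\cA$ of pieces such that:
\begin{enumerate}[{\bf ({A}1)}]
\item Each color has $(\theta'\pm\eta)n$ members. For $a\in V(F_0)$ and $v\in[n]$, there are $(\theta'\pm\eta)t$ members with $\phi(a)=v$. For $u\ne v$, there are at most $\eta t$ colors in which $\cA$ uses both $u$ and $v$.
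\item If $L$ is a balanced $(\theta^{5/4},n^{\eps/9})$-light set of elements disjoint from $\s(\cA)$, then $\s(\cA)+L=\s(\cA')$ for some family $\cA'$ of pieces.
\end{enumerate}
\item Add to $G_0$ an independent copy of $G_{n,p-p_0}$. Let $F'$ be obtained from $F$ by deleting the sinks of $\lceil\eta n\log^3n\rceil$ suitable cells. Then the union contains edge disjoint embeddings of $F'$, one for each color, in which each member of $\cA$ embeds a cell in its color. Each vertex is unused in $O(\eta t\log^3n)$ colors, and the holes of the deleted sinks form an $(O(\eta\log^3n),O(n^{\eps/10}))$-light set.
\end{enumerate}
\end{lemma}

Part (a) is the heart of the proof. We measure the distance $g$ from a vector to the nearest sum of pieces. Adding a piece never increases $g$, and it follows that adding a random piece to a large random family seldom changes $g$. An entropy argument shows that the sum of such a family hides which pieces were used, so we may also remove pieces that were never added. Short chains of these two operations show that a random family absorbs almost all of any given $L$. A bounded number of rounds then absorbs all of it. The random family is generated as follows.

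\begin{procedure}\label{proc}
The input is $q\in[\theta^2,\theta]$. Put $\mu=qtn$ and $\lambda=\mu/|\cP|$. Give each piece an independent Poisson clock of rate $\lambda$. When its clock rings, accept the piece unless it clashes with one already accepted. Let $M_s$ be the family accepted by time $s$.
\end{procedure}

Part (a) is proved in Section \ref{parta}. Part (b) uses the nibble and is proved in Section \ref{partb}. Section \ref{finish} deduces the theorems.

\subsection{Concentration bounds}
Besides the Chernoff bounds, including their version for adapted sums, we use two results.

\begin{fact}[Kim and Vu \cite{KV}]\label{kv}
Let $Y$ be a multilinear polynomial of bounded degree $k$, with nonnegative coefficients, in $n^{O(1)}$ independent indicators. Suppose that $\E Y\le E$ and that every partial derivative of positive order has expectation at most $E'\le E$. Then \qs\ $|Y-\E Y|\le\sqrt{EE'}(\log n)^{2k+1}$.
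\end{fact}

\begin{fact}[Ehard, Glock and Joos \cite{EGJ}]\label{egj}
Fix $\beta\in(0,1)$ and $k\ge2$, put $\gamma=\beta/(50k^2)$, and let $\Lambda$ be large. Let $\mathcal H$ be a $k$-uniform hypergraph with degrees at most $\Lambda$, codegrees at most $\Lambda^{1-\beta}$, and at most $\exp(\Lambda^{\gamma^2})$ edges. Given at most $\exp(\Lambda^{\gamma^2})$ nonnegative weight functions $\omega$ on its edges, there is a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Lambda^{-\gamma})\omega(\mathcal H)/\Lambda$ whenever $\omega(\mathcal H)\ge\Lambda^{1+\beta}\max\omega$.
\end{fact}

Our weights will be bounded and $\mathcal H$ will have at least $\Lambda^{1+\beta}$ edges. By raising weights where necessary, we then have for all the given $\omega$
\begin{equation}\label{weights}
\omega(\mathcal M)=(1\pm\Lambda^{-\gamma})\omega(\mathcal H)/\Lambda+O(\Lambda^\beta).
\end{equation}

\subsection{Properties of layered graphs}
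\begin{lemma}\label{band}
Fix $B$ and $m>m_0\ge1$. There is $b$ such that every graph $F$ with bandwidth at most $B$ and $m_2(F)\le m_0$ is $(b,m)$-layered.
\end{lemma}
\begin{proof}
Cut the bandwidth ordering into intervals that are alternately \emph{separators} of length $B$ and \emph{gaps} of large constant length. Let $S$ be the union of the separators. In each gap choose a subset $W$ maximizing $e(W)+e(W,S)-m|W|$. The maximum is nonnegative and $e(W)+e(W,S)\le m_0(|W|+2B)$, so $|W|\le2Bm_0/(m-m_0)$. Hence each full gap has $B$ consecutive vertices outside $W$. So $S$ and the sets $W$ induce a graph with bounded components, and these components form the first layer. What remains of each gap is a block of the second layer, and it satisfies (ii) by the maximality of $W$.
\end{proof}

For $F$ and $p$ as in Theorem \ref{main}, Definition \ref{layered} gives
\begin{equation}\label{dens}
n^{|U'|}p^{e(U')+e(U',R(U))}\ge n^\eps,\qquad n^{v(J)-1}p^{e(J)}\ge n^\eps,\qquad n^{v(J)-2}p^{e(J)-1}\ge n^\eps.
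\end{equation}
These hold, respectively, for nonempty subsets $U'$ of a block $U$, for $J\subseteq F$ with $v(J)\ge2$, and for $J\subseteq F$ with $e(J)\ge2$.

With $\lambda$ as in Procedure \ref{proc}, define for a set $Z$ of elements
\[x(Z)=\lambda\,|\{P:Z\subseteq\s(P)\}|,\qquad x^Z=\prod_{z\in Z}x(z).\]
Suppose that $Z$ lies in a piece and involves $i$ colors and $v$ vertices. Then $x(Z)=\Theta(\mu t^{-i}n^{-v})$. In particular, $x(z)$ has order $qp$, $q$ or $qn^{1-|R_0|}$ for an edge, a slot or a hole. Apply the three parts of \eqref{dens} according as $Z$ contains a hole, a slot but no hole, or only edges. Since $\kappa$ is small, we obtain
\begin{equation}\label{spread}
x(Z)\le n^{-\eps/2}x^Z\qquad\text{whenever }|Z|\ge2.
\end{equation}

\section{Proof of Lemma \ref{key}(a)}\label{parta}
Fix $q$ and run Procedure \ref{proc}. The pieces that clash with a given piece have total rate $O(q)$. For a clash-free family $\cN$, we obtain $\P(M_s=\cN)$ by integrating $\lambda^{|\cN|}\exp(-\int_0^s a(u)\,du)$ over the acceptance times, where $a(u)$ is the total rate of the pieces still acceptable at time $u$. Hence, if $\cN+P$ is clash-free,
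\begin{equation}\label{ratio}
s\lambda\le\frac{\P(M_s=\cN+P)}{\P(M_s=\cN)}\le s\lambda e^{O(q)},\qquad \P(M_s=\emptyset)=e^{-s\mu}.
\end{equation}

A \emph{cover} of an element $z$ is a uniformly random piece $P_z$ with $z\in\s(P_z)$. For a multiset $A$ of elements, take independent covers and put
\[Q(A)=\sum_{z\in A}(\s(P_z)-z).\]
We write $Q(T)$ for $Q(\s(T))$, and similarly for families of pieces. Covers are independent of Procedure \ref{proc}.

The first lemma says that $Q(T)$ cannot be detected. Its viewpoint is that of planting, as in \cite{MNSZ}, and its proof uses the random order entropy argument of Radhakrishnan \cite{Ra} and of Linial and Luria \cite{LL}.

\begin{lemma}\label{hide}
For every $s\in[1/2,1]$ and every piece $T$, the total variation distance between $\s(M_s)+Q(T)$ and $\s(M_s)$ is $O(q^{1/3})$.
\end{lemma}
\begin{proof}
In this proof we write $M,\lambda,\mu,x$ for $M_s,s\lambda,s\mu,sx$. By \eqref{ratio}, $\E|M|=(1-O(q))\mu$. Let $S=\s(M)$ and define
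\[y_0=\lambda/x^{\s(T)},\qquad y_T=\P(T\in M\mid S),\qquad y'_T=\min\{y_T,n^{\eps/4}y_0\}.\]
The number $y_0$ does not depend on $T$.

By \eqref{ratio}, the entropy of $M$ satisfies $\Ent(M)\ge\mu(\log(1/\lambda)+1)-O(q\mu\log n)$. By subadditivity,
\[\Ent(S)\le\sum_zx(z)\bigl(\log(1/x(z))+1\bigr)=\mu\bigl(\log(1/x^{\s(T)})+r\bigr).\]
Subtracting gives
\begin{equation}\label{lower}
\Ent(M\mid S)\ge\mu\bigl(\log(1/y_0)-(r-1)\bigr)-O(q\mu\log n).
\end{equation}

Call $T$ \emph{degenerate} if $\s(T)\subseteq S$ and two of its elements lie in the same member of $M$. By \eqref{spread}, this has probability $O(n^{-\eps/2}x^{\s(T)})$. It follows that
\begin{equation}\label{contain}
\P(\s(T)\subseteq S)\le(1+O(q))x^{\s(T)}.
\end{equation}
It also follows that $\E\sum_{z\in S}\beta_z=O(n^{-\eps/4}\mu)$, where $\beta_z$ is the sum of $y'_T$ over degenerate $T$ containing $z$.

To bound $\Ent(M\mid S)$ from above, give the elements of $S$ independent uniform marks in $[0,1]$ and scan them in decreasing order. When $z$ is not in a revealed piece, reveal the member of $M$ containing it. Encode this member using the probabilities $y'_T/Y_z$, where $Y_z$ is the sum of $y'_T$ over the pieces that contain $z$ and no element of a revealed piece.

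Condition on $M$ and on $z$ having mark $u$. Then $z$ is the first element of its piece to be scanned with probability $u^{r-1}$. Given this, a non-degenerate $T$ containing $z$ contributes to $Y_z$ with probability $u^{r(r-1)}$. The $y_T$ with $z\in\s(T)$ sum to $1$, so the conditional mean of $Y_z$ is at most $u^{r(r-1)}+\beta_z$. Jensen's inequality and the substitution $w=u^r$ give
\[\Ent(M\mid S)\le\E\sum_Ty_T\log\frac1{y'_T}+\frac1r\,\E\sum_{z\in S}\int_0^1\log(w^{r-1}+\beta_z)\,dw.\]
The integral is at most $-(r-1)+O(\beta_z^{1/r})$, and $\E\sum_z\beta_z^{1/r}=O(q\mu)$ by H\"older's inequality. Comparing with \eqref{lower}, we get
\[\E\sum_Ty_T\log(y'_T/y_0)\le O(q\mu\log n).\]

Now $y_T\log(y'_T/y_0)-y_T+y_0\ge(\sqrt{y_T}-\sqrt{y_0})^2$. Sum this over all $T$ with $\s(T)\subseteq S$, use \eqref{contain}, and apply the Cauchy--Schwarz inequality. This yields
\[\E\sum_{T:\,\s(T)\subseteq S}|y_T-y_0|=O(\mu\sqrt{q\log n}).\]
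By symmetry all $T$ contribute equally. So for each $T$,
\[\sum_{S'\supseteq\s(T)}\left|\frac{\P(S=S',\,T\in M)}{\lambda}-\frac{\P(S=S')}{x^{\s(T)}}\right|=O(q^{1/3}).\]

By \eqref{ratio}, the first of these two measures on sets $S'$ is within $O(q)$ of the law of $S+\s(T)$. The second is within $O(q)$ of the law of $S+Q(T)+\s(T)$. Indeed, by \eqref{ratio} it dominates the part of that law on which the covers clash neither with each other nor with $M$. This part has mass $1-O(q)$, while the second measure has mass at most $1+O(q)$ by \eqref{contain}. Subtracting $\s(T)$ finishes the proof.
\end{proof}

From now on $M=M_s$, where $s\in[1/2,1]$ is random with density proportional to $\exp(s\log^2n)$. Adding an independent vector does not increase total variation distance. So if $A-A'$ is a signed sum of $O(1)$ vectors $\s(T)$, then Lemma \ref{hide} gives
\begin{equation}\label{swap}
d_{TV}\bigl(\s(M)+Q(A),\ \s(M)+Q(A')\bigr)=O(q^{1/3}).
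\end{equation}

Let $g(A)$ be the minimum of $|A-\s(\cN)|$ over all multisets $\cN$ of pieces. Then $g$ is $1$-Lipschitz, and $0\le g(A)-g(A+\s(P))\le r$ for every piece $P$.

Lemma \ref{hide} alone does not control the effect of $Q(T)$ on the mean of $g$, because $g$ may have large fluctuations. The next lemma provides this control.

\begin{lemma}\label{step}
There is a constant $C_0$ with the following property. Let $n^{-\eps/4}\le\alpha\le1$, let $\cT$ be a nonempty $(\alpha q,n^{\eps/4})$-light multiset of pieces, and let $T$ be uniform in $\cT$. Let $f(A)=g(A+B)$, where $B$ is fixed and $|B|\le n^3$. Then
\[\bigl|\E f(\s(M)+Q(T))-\E f(\s(M))\bigr|\le\frac{\alpha(\log n)^{C_0}}{|\cT|}\,\E f(\s(M))+O(q^{1/3}).\]
\end{lemma}
\begin{proof}
Put $\xi=\alpha/|\cT|$ and $\nabla_Pf(A)=f(A)-f(A+\s(P))\in[0,r]$. Lightness gives $\xi\ge1/\mu$. Call a quantity \emph{small} if it is at most $\xi(\log n)^{O(1)}\E f(\s(M))+O(q^{1/3})$. We will pass from $\s(M)$ to $\s(M)+Q(T)$ by adding and removing $O(1)$ pieces, so that each move has a small expected effect on $f$.

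\medskip\noindent\emph{Step 1: adding random pieces.}
Let $h(s)=\E f(\s(M_s))$. Then $-h'(s)=\lambda\,\E\sum_P\nabla_Pf(\s(M_s))$, where the sum is over pieces that do not clash with $M_s$. Integrate by parts against the density of $s$. The boundary term at $1$ is nonpositive and the one at $1/2$ is negligible, so
\begin{equation}\label{dirichlet}
\lambda\,\E\sum_{P\text{ not clashing with }M}\nabla_Pf(\s(M))\le\log^2n\cdot\E f(\s(M))+n^{-10}.
\end{equation}

Let $(P_0,\ldots,P_k)$ be a random tuple of pieces, independent of $M$, with $k=O(1)$. Call it \emph{diffuse} if its members clash with probability $O(q)$ and, for every index set $I\ni0$, each value of $(P_i)_{i\in I}$ has probability $O(\xi\lambda^{|I|})$. We claim that for a diffuse tuple
\begin{equation}\label{drop}
\E\,\nabla_{P_0}f\bigl(\s(M)+\s(P_1)+\cdots+\s(P_k)\bigr)\quad\text{is small.}
\end{equation}
Clashes within the tuple or with $M$ contribute $O(q)$. By \eqref{ratio}, the rest is at most $\E\sum_P\rho(M,P)\nabla_Pf(\s(M))$, summed as in \eqref{dirichlet}, where
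\[\rho(M,P)=(2/\lambda)^k\sum_{\text{distinct }P'_1,\ldots,P'_k\in M}\P\bigl((P_0,\ldots,P_k)=(P,P'_1,\ldots,P'_k)\bigr).\]
Replace $M$ here by the larger family of pieces whose clocks ring by time $1$. This gives a polynomial in independent indicators whose mean and expected derivatives are all $O(\xi\lambda)$. By Fact \ref{kv}, \qs\ $\rho(M,P)\le\xi\lambda(\log n)^{O(1)}$ for all $P$. Now \eqref{drop} follows from \eqref{dirichlet}.

Call a random set $Z$ of $O(1)$ elements \emph{thin} if any two of its elements share at most one point, and $\P(Z'\subseteq Z)=O(\xi x^{Z'})$ for every nonempty $Z'$. A cover of $z$ takes each of its values with probability $\lambda/x(z)$. Therefore independent covers of the elements of a thin set, in any order, form a diffuse tuple.

\medskip\noindent\emph{Step 2: some thin sets.}
Choose $T$ and covers $P_z$ for $z\in\s(T)$, and let $Y=Q(T)$ be the resulting vector. Choose covers $P_y$ for $y\in Y$, and let $Y'=Q(Y)$. For each point of $T$ choose a random \emph{twin} point of the same kind. With probability $1-O(1/t)$ all the newly chosen points are distinct and lie outside $T$. We condition on this, at a cost of $O(q)$.

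We show that $Y$ is thin. Its elements pairwise share at most one point. Fix $Z'$ and a partition $Z'=\bigcup_zZ_z$, indexed by the $r$ positions of elements in a piece. We bound the probability that $Z_z\subseteq\s(P_z)-z$ for all $z\in\s(T)$. Given $T$, each nonempty $Z_z$ contributes a factor $x(Z_z+z)/x(z)\le n^{-\eps/2}x^{Z_z}$. There are three cases.
\begin{itemize}
\item There are $O(n^{\eps/4})$ choices of $T$ that share at least two points with $Z'$. They contribute $O(n^{-\eps/4}x^{Z'}/|\cT|)$ in total.
\item Suppose that $T$ shares exactly one point with $Z'$. Put $w=n$ if that point is a vertex and $w=t$ if it is a color. There are $O(\alpha\mu/w)$ such $T$. All other points of $Z'$ must be chosen by the covers, so each factor is also $O(x^{Z_z}w/\mu)$. Using this for one factor gives $O(\xi x^{Z'})$.
\item If $T$ shares no point with $Z'$, then each factor is $O(x^{Z_z}/\mu)$. This again gives $O(\xi x^{Z'})$.
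\end{itemize}

Next, $Y\cup\s(P_y)$ is thin for each $y\in Y$. To see this, fix $Z'$ and a nonempty $Z''$, and consider the event that $Z'\subseteq Y$ and $Z''\subseteq\s(P_y)-y$. Values $y\in Z'$ contribute $O(\xi x^{Z'}x^{Z''})$ by \eqref{spread}. The other values contribute
\[\sum_{y\notin Z'\cup Z''}O\bigl(\xi x^{Z'}x(y)\bigr)\frac{x(Z''+y)}{x(y)}=O\bigl(\xi x^{Z'}x(Z'')\bigr)=O(\xi x^{Z'}x^{Z''}).\]

Finally we express $Y'$ using well distributed pieces. We start from
\begin{equation}\label{yprime}
Y'=\sum_{y\in Y}\s(P_y)-\sum_{z\in\s(T)}\s(P_z)+\s(T).
\end{equation}
Let $\psi_0$ replace every point of $T$ by its twin. For a point $v$ of $T$, let $\psi_v$ do the same but leave $v$ fixed. Every element of $Y'$ contains at most one point of $T$. Checking one element at a time, we get
\[Y'=\psi_0(Y')+\sum_{v}\bigl(\psi_v(Y')-\psi_0(Y')\bigr).\]
Substituting \eqref{yprime} gives
\begin{equation}\label{rep}
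Y'=\sum_i\s(T_i^+)-\sum_j\s(T_j^-),
\end{equation}
with $O(1)$ terms. Each piece $T_i^\pm$ keeps at most one point of $T$, and its other points are uniform up to a constant factor. A given vertex lies in $T$ with probability at most $\xi\mu/n$, and a given color with probability at most $\xi\mu/t$. So each value of $T_i^\pm$ has probability $O(\xi\lambda)$. Thus $T_i^\pm$ is a diffuse tuple of length one, and $\s(T_i^\pm)$ is thin by \eqref{spread}.

\medskip\noindent\emph{Step 3: the chain.}
Our states have the form $\s(M)+N+Q(A)$, where the covers in $Q(A)$ are new and independent. We use two moves and their reverses:
\begin{enumerate}[{\bf (1)}]
\item add $\s(P)$ to $N$, for some piece $P$;
\item add an element $z$ to both $N$ and $A$.
\end{enumerate}
Each move adds one piece to the state. In move (2) that piece is a new cover of $z$.

Start with $N=A=0$. For each $T_i^+$, apply (2) to all its elements and then reverse (1). For each $T_j^-$, apply (1) and then reverse (2) for all its elements. By \eqref{rep} we now have $N=0$ and $A=Y'$. For each $y\in Y$ in turn, apply (1) with $P_y$, and then reverse (2) for the elements of $\s(P_y)-y$. We end with $N=Y$ and $A=0$, which is the state $\s(M)+Q(T)$.

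Consider one move. Let $\s(M)+N+Q(A)$ be the smaller of its two states, and let $P$ be the piece added to it. The expected absolute change in $f$ is $\E\nabla_Pf(\s(M)+N+Q(A))$. At all times $N-A$ is a signed sum of $O(1)$ pieces. Condition on $P$ and on all the choices in Step 2. Since $\nabla_Pf$ is bounded, \eqref{swap} lets us replace $Q(A)$ by $Q(N)$ at a cost of $O(q^{1/3})$.

The vector $N+Q(N)$ is the sum of independent covers of the elements of $N$. So we have an expression of the form \eqref{drop}, and we check that its tuple is diffuse.
\begin{itemize}
\item In move (1) with $T_i^\pm$ we have $N=0$, and the tuple is $(T_i^\pm)$.
\item In move (1) with $P_y$, the tuple consists of covers of a subset of $Y$.
\item In move (2), it consists of covers of a subset of $\s(T_i^\pm)$ or of $Y\cup\s(P_y)$.
\end{itemize}
All these tuples are diffuse by Step 2. Summing over the $O(1)$ moves proves the lemma.
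\end{proof}

To apply this we need an economical integral decomposition. The four-cycle identity in the next proof goes back to Wilson \cite{Wi}.

\begin{lemma}\label{lattice}
Let $\theta^3\le\alpha\le1$, and let $L$ be a balanced $(\alpha,n^{\eps/8})$-light set. Then $L=\s(\cT^+)-\s(\cT^-)$ for some $(O(\alpha),n^{\eps/4})$-light multisets $\cT^\pm$ of size $O(|L|)$.
\end{lemma}
\begin{proof}
First subtract a cover of each hole of $L$. By balance, the slot coefficients in each color now sum to zero, so we can pair them into terms $(c,v)-(c,v')$. For each term, take a random piece $P$ of color $c$ that avoids $v'$ and sends a fixed vertex of $U_0$ to $v$. Obtain $P'$ by replacing $v$ with $v'$, and subtract $\s(P)-\s(P')$.

What remains is a vector of edges with all degrees zero. It splits into closed walks $v_1\ldots v_{2k}$ whose edges alternate in sign. For each walk choose random vertices $w_1,\ldots,w_{2k}$, and subtract the alternating four-cycles $v_iv_{i+1}w_{i+1}w_i$ with signs that cancel the walk. The edges $v_iw_i$ cancel as well. This leaves an alternating walk $w_1\ldots w_{2k}$, which the chords $w_iw_{2k+1-i}$ split into alternating four-cycles.

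Each alternating four-cycle can be written as
\[uv-uv'-u'v+u'v'=\s(P_{uv})-\s(P_{uv'})-\s(P_{u'v})+\s(P_{u'v'}).\]
Here the four pieces send the ends of a fixed edge of $H$ to the indicated vertices, and agree in all other points, which are random. The identity holds because no other element contains both ends of that edge.

Throughout, random points are chosen to keep the vertices of each piece and each four-cycle distinct. There are boundedly many stages, and each attaches $O(1)$ random points to each member of an $(O(\alpha),O(n^{\eps/8}))$-light multiset of size $O(|L|)$. In expectation, the random points add $O(\alpha t)$ to the count at a vertex, $O(\alpha n)$ at a color and $O(1)$ at a pair. The Chernoff bounds complete the proof.
\end{proof}

\begin{lemma}\label{weak}
There is a constant $C$ such that every balanced $(q/\log^Cn,n^{\eps/8})$-light set $L$ satisfies $\E g(\s(M)+L)=O(q^{1/3}|L|)$.
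\end{lemma}
\begin{proof}
Take $C=C_0+2$, and take $\cT^\pm$ from Lemma \ref{lattice}. Let $T_1,\ldots,T_\ell$ be one of these two multisets in random order. Let $B$ be an independent random vector with $|B|=O(n^2)$, and put
\[a_i=\E g\bigl(\s(M)+B+Q(T_1)+\cdots+Q(T_i)\bigr).\]
Condition on $B$ and on the first $i$ pieces and their covers, and apply Lemma \ref{step} to the remaining pieces. This gives
\[|a_{i+1}-a_i|\le O\left(\frac{a_i}{(\ell-i)\log^2n}\right)+O(q^{1/3}).\]
The coefficients of the $a_i$ sum to $o(1)$. Hence each of $a_0$ and $a_\ell$ is at most twice the other, plus $O(q^{1/3}|L|)$.

Now $g(\s(M)+L+Q(L))=0$, since $L+Q(L)$ is a sum of pieces. Taking $B=L+Q(L)$ and the multiset $\cT^-$, we get
\[\E g\bigl(\s(M)+L+Q(L)+Q(\cT^-)\bigr)=O(q^{1/3}|L|).\]
But $Q(L)+Q(\cT^-)$ has the same law as $Q(\cT^+)$. So a second application, with $B=L$ and the multiset $\cT^+$, gives the result.
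\end{proof}

\noindent{\bf Proof of Lemma \ref{key}(a):}
Let $J=\lceil30/\kappa\rceil$ and $\theta'=J\theta$. Take $J$ copies of $\cP$, with labels $1,\ldots,J$. Let $\cD$ contain each labeled piece independently with probability $\theta tn/|\cP|$. Then \qs\ each pair of points lies in at most $\log n$ members of $\cD$. Let each pair of points choose, uniformly and independently, one of the members containing it. Let $\cA$ consist of the members chosen by all of their pairs. This family is clash-free.

By Fact \ref{kv}, \qs\ only $O(\theta^2t)$ members of $\cD$ at any vertex, and $O(\theta^2n)$ in any color, are involved in clashes. So (A1) follows \qs\ from the Chernoff bounds for $\cD$.

\medskip\noindent\emph{One round of absorption.}
Let $q_j=\theta^{5/4}(\log n)^{(C+1)j}$. Fix $j\in[J]$ and a nonempty set $L$ satisfying the hypotheses of Lemma \ref{weak} with $q=q_j$. Let $\lambda$ be the rate corresponding to this $q$, and let $C_1$ be a large constant. For a family $\mathcal F$ of pieces, let $g^*(\mathcal F)$ be the minimum of $g(\s(\cN)+L)$ over the $(C_1q_j,1)$-light subfamilies $\cN\subseteq\mathcal F$. Such subfamilies are clash-free. Adding a piece to $\mathcal F$ cannot increase $g^*$, and decreases it by at most $r$.

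Write $\cP_a$ for a family containing each piece independently with probability $a$. We can couple $M\subseteq\cP_\lambda$. So Lemma \ref{weak}, Markov's inequality and the Chernoff bounds give
\begin{equation}\label{half}
\P\bigl(g^*(\cP_\lambda)\le\theta^{1/4}|L|\bigr)\ge1/2.
\end{equation}

Let $\cA_j$ be the part of $\cA$ with label $j$. We bound the probability that $g^*(\cA_j)>\theta^{1/10}|L|$ by a comparison of the kind introduced by McDiarmid \cite{Mc}. Condition on a family $\cD$ in which each pair lies in at most $\log n$ members. One pair at a time, replace its choice by independent coins, approving each member through the pair with probability $1/\log n$. This cannot increase the probability of success. Indeed, a clash-free family uses at most one member through the pair. So, given all other choices, either the pair is irrelevant or success means approving one of $k$ particular members. The coins do this with probability at most $k/\log n$, and the original choice does it with at least this probability.

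It is therefore enough to bound
\[e^{-h}:=\P\bigl(g^*(\cP_{K\lambda})>\theta^{1/10}|L|\bigr),\qquad\text{where }K=\theta^{-1/4}(\log n)^{-O(1)}.\]
We use a sequential coupling, as in Marton \cite{Ma}. Condition $\cP_{K\lambda}$ on this event, expose the pieces one at a time, and let $\pi_P$ be the conditional probability that $P$ is present. By the chain rule, the expected sum of the relative entropies of $\mathrm{Bernoulli}(\pi_P)$ with respect to $\mathrm{Bernoulli}(K\lambda)$ equals $h$. A term with $\pi_P<\lambda$ is at least $K\lambda/2$.

Using common uniform variables, we can thus couple the conditioned family with $\cP_\lambda$ so that it misses at most $2h/K$ members of $\cP_\lambda$ in expectation. By \eqref{half} and Markov's inequality,
\[\theta^{1/10}|L|\le\theta^{1/4}|L|+8rh/K.\]
Hence $h\ge\theta^{-1/10}|L|$. There are $n^{O(\ell)}$ sets of $\ell$ elements. So \qs\ $g^*(\cA_j)\le\theta^{1/10}|L|$ for all $j$ and all admissible $L$ simultaneously.

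\medskip\noindent\emph{Iterating.}
Let $L_0=L$ be as in (A2). Given $L_{j-1}$, take $\cN_j\subseteq\cA_j$ attaining $g^*(\cA_j)$, and a multiset of pieces attaining $g(\s(\cN_j)+L_{j-1})$. For each unit by which an element is over-covered, delete a piece containing it. This writes $\s(\cN_j)+L_{j-1}$ as a sum of pieces plus a set $L_j$, where
\[L_j\subseteq\s(\cN_j)\cup L_{j-1},\qquad |L_j|\le r\theta^{1/10}|L_{j-1}|.\]
The set $L_j$ is balanced and $(O(q_j),n^{\eps/9}+j)$-light, so it is admissible in the next round. Since $|L_0|\le n^2$, we have $L_J=\emptyset$. Keeping the unused members of $\cA$ as they are, we obtain (A2).

\medskip\noindent\emph{Finding the family in $G_0$.}
We have shown that \qs\ $\cD$ contains a clash-free family satisfying (A1) and (A2). We transfer this to $G_0$ by a second comparison, in the spirit of Riordan \cite{Ri2}. Put
\[e_0=e(F_0),\qquad W=(\log n)^{2e_0+4},\qquad \pi=\theta pW^{e_0},\qquad p_0=W\pi.\]
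Generate $\cD$ by giving each labeled piece one coin of probability $\pi$ for each edge of its image, and one further coin of probability $\theta tn/(|\cP|\pi^{e_0})$. The last number is at most $1$ by \eqref{dens}. A piece is present if all its coins succeed.

For one edge $e$ of $K_n$ at a time, replace all the coins at $e$ by one common coin of probability $p_0$. Let $X_e$ count the pieces whose image contains $e$ and whose other coins succeed. By the choice of $\pi$ and by \eqref{dens}, the mean and the expected derivatives of $X_e$ are $O(1)$. So \qs\ $X_e\le W$, by Fact \ref{kv}.

A clash-free family uses $e$ at most once. Hence, when $X_e\le W$ and the coins at $e$ matter, the separate coins give success with probability at most $W\pi=p_0$, while the common coin gives success with probability $p_0$. Each replacement therefore lowers the probability of containing a suitable family by at most $n^{-\omega(1)}$. At the end the common coins form $G_{n,p_0}$, which contains the image of every present piece. \qed

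\section{Proof of Lemma \ref{key}(b)}\label{partb}
Fix $G_0$ and $\cA$. Let $G^*$ be $G_0$ with the images of $\cA$ removed. By (A1) and the Chernoff bounds, we may assume that all degrees of $G^*$ are $np^*+O(\eta t)$, where $p^*=p_0-2e_0\theta't/n$. We embed almost all blocks by the nibble, one class at a time, and embed the rest greedily.

\medskip\noindent\emph{Classes and roles.}
Treat each cell as a single block of a new first layer. This does not change the roots of any other block. Call two blocks, or vertices in them, \emph{near} if the blocks are at distance at most $b+1$. Split the layers into boundedly many so that distinct blocks of a layer are never near. The cells remain one layer.

Working from the last layer to the first, divide each layer into boundedly many \emph{classes}. The blocks of a class, with their roots, are identified with one rooted graph. We also require that corresponding vertices behave alike towards each class in a later layer: they agree on whether they are near one of its blocks, and on which root of such a block they are, if any. A \emph{role} is a class together with a position in its block.

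Split the largest class of cells into three. Class 1 has $\lceil(\theta'+\eta)n\rceil$ cells. Class 2 has $\lceil\eta n\log^3n\rceil$ cells, and we delete their sinks to form $F'$. Class 3 has the remaining $\Theta(n)$ cells. Number the other classes in order of layer. Let class $j$ have $\nu_jn$ blocks.

In each color, use the members of $\cA$ to embed cells of class 1. The slots at all their vertices thereby receive roles of class 1. Give every other slot at most one label, independently. The labels are:
\begin{itemize}
\item the roles of the classes $j\ge2$ with $\nu_j\ge\eta$, each having \emph{density} $\nu_j$;
\item one \emph{reserve} label for each class, having density $\eta\log n$.
\end{itemize}
A label of density $\nu$ is given with probability $\nu/(1-\nu_1v(F_0))$. The deleted sinks ensure that these probabilities sum to less than $1$.

By (A1) and the Chernoff bounds, the following hold \qs\ for labels of densities $\nu,\nu'$, up to factors $1+O(\eta)$. Each color has $\nu n$ slots with the first label, and each vertex has $\nu t$. For $u\ne v$, there are $\nu\nu't$ colors $c$ in which $(c,u)$ has the first label and $(c,v)$ the second. If the first label is replaced by a role of class 1, the last count is $(\nu_1+O(\eta))\nu't$.

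\medskip\noindent\emph{Invariants.}
A block is \emph{ready} in a color if its roots have been embedded. It \emph{fails} if it is ready but is not embedded in its turn. A block that is not embedded has failed or has a failed ancestor, so it and its roots are near a failed block. A \emph{test set} is either $[t]$ or a set
\[\cC_w=\{c:(c,w)\text{ has a reserve label}\},\qquad w\in[n].\]
We maintain the following properties, which hold after class 1.
\begin{enumerate}[{\bf ({I}1)}]
\item Each color has $O(\eta n)$ failed blocks.
\item For each vertex $v$ and test set $\cC$, there are $O(\eta|\cC|)$ colors of $\cC$ in which $v$ is the image of a vertex near a failed block.
\item Each pair of vertices is the image of two near vertices in $O(n^{\eps/10})$ colors.
\end{enumerate}

\noindent\emph{The nibble for one class.}
Let $j\ge2$ and $\nu=\nu_j$. A \emph{task} is a color together with a ready block of class $j$. The earlier vertices of $F'$ that are near class $j$ form a union of roles of total density $O(\nu)$. So for every vertex $v$ and test set $\cC$,
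\begin{equation}\label{neartasks}
\text{$O(\nu|\cC|)$ tasks with color in $\cC$ are near a preimage of $v$.}
\end{equation}
If $\nu<\eta$ we let all tasks fail, and the invariants persist.

Suppose that $\nu\ge\eta$. Let each block have $k$ vertices and $e$ edges, including the edges to its roots. Put
\[p_j=2e\nu t/n,\qquad D=(\nu n)^kp_j^{\,e},\]
with $D=(\nu n)^k$ if $e=0$. Expose a new copy of $G_{n,p_j}$, and discard its edges that lie in previously exposed graphs. Those graphs have maximum degree $O(np)=o(\eta n)$, so this affects only the error terms below.

A \emph{placement} embeds the block of a task using new edges and slots with the correct roles. Form a hypergraph whose vertices are the tasks, slots and new edges, and whose edges are the placements. The label counts give the following expected degrees, where for an edge we condition on its presence.
\begin{itemize}
\item A task has expected degree $(1+O(\eta))D$, and a slot has at most this.
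\item An edge has expected degree at most $(1+O(\eta/\nu))D$. Indeed, it can correspond to an edge of the rooted graph in $2e$ ways. Each contributes at most $(1+O(\eta/\nu))\nu^2t\cdot D/(\nu np_j)$, whether or not one of its ends is a root.
\item By (I1), the expected number of placements giving a specified role to a specified vertex is at least $(1-O(\eta/\nu))\nu tD$.
\end{itemize}

Now take a set $Z$ of at least two vertices of this hypergraph. Suppose that it involves $k'$ non-root vertices, $k''$ roots and $e'$ edges. Given that these edges are present, each compatible task has $O(D(\nu n)^{-k'}p_j^{-e'})$ placements containing $Z$ in expectation. The number of compatible tasks is:
\begin{itemize}
\item $O(n^{\eps/10})$ if $Z$ involves a task, or a slot and a root, or two roots, by (I3);
\item $O(n)$ if $Z$ involves a slot and no root;
\item $O(tn^{1-k''})$ if $Z$ consists of edges and $k''\le1$.
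\end{itemize}
By the three parts of \eqref{dens}, the expected number of placements containing $Z$ is at most $n^{-\eps/2}D$. Fact \ref{kv} now shows that \qs\ all degrees are within $\eta D$ of their means, and all codegrees are at most $n^{-\eps/3}D$. It also applies, with $E'=O(D)$, to the number of placements in any specified family.

For class 3 we make one change, in order to use up $G^*$. The new graph has density $p_3-p^*$, and a placement may use at most one edge of $G^*$. These blocks have no roots, so the means are computed from the degrees of $G^*$, using the Chernoff bounds for the labels. Placements with an edge of $G^*$ make up an $O(p^*/p)$ fraction of each mean, except for the degree of an edge of $G^*$, where we need only an upper bound. The slots occupied by $\cA$ change these contributions by a relative $O(\theta)$ in the bounds above. Since $(p^*/p)^2+\theta p^*/p=o(\eta)$, all three estimates remain valid. So does the estimate for $Z$: the edge of $G^*$ is added to $Z$ if both its ends are specified, and otherwise has a free end with $O(np^*)$ choices.

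Apply Fact \ref{egj} with $\Lambda=(1+O(\eta/\nu))D$, and with $\beta$ so small that $\Lambda^\beta\le n^{\eps/10}$. As $D\ge n^{\eps/2}$ and $\kappa$ is small, $\Lambda^{-\gamma}\le\eta$. We use \eqref{weights} for four kinds of weights.
\begin{itemize}
\item Count the placements of a given set of $\ell$ tasks. Then $O(\ell\eta/\nu+n^{\eps/10})$ of these tasks fail. Applied to each color, this gives (I1). Applied to the sets in \eqref{neartasks}, it gives (I2) for vertices embedded earlier.
\item Count the placements with color in $\cC$ that put $v$ in a block near an earlier failure. By (I1) there are $O(\nu|\cC|\cdot\eta n\cdot D/(\nu n))=O(\eta|\cC|D)$ of them. This gives (I2) for newly embedded vertices.
\item Count the placements that make a given pair the image of two near vertices. Their expected number is $O(D)$, so \qs\ there are at most $D(\log n)^{O(1)}$. This gives (I3).
\item Count the placements giving a specified role to $v$. This shows that only $O(\eta t)$ slots at $v$ with that role remain unused.
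\end{itemize}

\noindent\emph{Greedy completion.}
Go through the classes again, starting with class 1. The tasks are now the blocks of the class that are not yet embedded, and all of them are ready. Placements use the slots with the reserve label of the class, and a new random graph of density $p'=\eta p\log^2n$, from which previously exposed edges are discarded. Put $\nu=\eta\log n$ and $D=(\nu n)^k(p')^e$.

Each color has $O(\eta n)$ tasks. For $u\ne v$, there are $O(\nu^2t)$ tasks with color in $\cC_v$ and a root at $u$. This follows from (I2) for roots embedded before the greedy completion, and from the label counts for roots embedded during it. The calculations above now show that \qs:
\begin{itemize}
\item each task has degree $(1+o(1))D$;
\item each slot has degree $O(D\eta/\nu)=O(D/\log n)$;
\item each edge has degree $O(D\nu p/p')=O(D/\log n)$;
\item all codegrees are at most $n^{-\eps/3}D$.
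\end{itemize}

Treat the tasks in turn, choosing uniformly among the placements disjoint from those already chosen. Stop if some untreated task has fewer than $D/2$ placements left. Until then, each placement is chosen with conditional probability at most $2/D$. So the conditional expectations of the losses of a fixed task sum to $O(D/\log n)$, while a single step costs it $O(n^{-\eps/3}D)$ placements. By the Chernoff bound, \qs\ we never stop.

At most $D(\log n)^{O(1)}$ placements are relevant to a given pair in (I3). So the same bound shows that (I3) persists.

\medskip\noindent\emph{Conclusion.}
We have embedded $F'$ in every color. Each vertex has $O(\eta t\log^3n)$ slots that are unlabeled or reserved, and $O(\eta t)$ other unused slots. The roots of the deleted sinks occupy slots with roles or reserve labels of class 2. Together with (I3), this gives the lightness of their holes.

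Finally, the densities of the new random graphs sum to at most
\[\frac{2t\,e(F')}{n^2}-p_0+O(\eta p\log^2n)=\frac dn\bigl(1-\Omega(\eta\log^3n)\bigr)-p_0\le p-p_0.\]
So their union can be placed inside $G_{n,p-p_0}$. \qed

\section{Finishing the proofs of Theorems \ref{main} and \ref{cor}}\label{finish}
\noindent{\bf Proof of Theorem \ref{main}:}
The union of the two random graphs in Lemma \ref{key} can be placed inside $G_{n,p}$. Also \qs\ $\delta(G_{n,p})\ge np/2$. So \qs\ $G_{n,p}$ contains the structures of that lemma for every possible value of $d$.

Let $G'\supseteq G_{n,p}$ be $d$-regular. Let $L$ consist of the edges of $G'$ and the slots that the $t$ embeddings of $F'$ do not use, together with the holes of the deleted sinks. In each color, the number of unused slots is $|U_0|$ times the number of these holes. A vertex lacks $\Delta$ edges in each color where it is unused, and lacks its degree in $H$ in each color where it is a root of a deleted sink. Since $d=\Delta t$, the set $L$ is balanced.

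Balance bounds the number of edges of $L$ at each vertex. So by Lemma \ref{key}(b), $L$ is $(\theta^{5/4},n^{\eps/9})$-light. By (A2), $\s(\cA)+L=\s(\cA')$ for some family $\cA'$.

Remove from the embeddings the sinks of the members of $\cA$. The hole of each missing sink now lies in exactly one member of $\cA'$, and we embed the sink as that member embeds $U_0$. Every unused slot and every unused edge of $G'$ is then used exactly once. So each color is a spanning copy of $F$, and these copies decompose $G'$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{cor}:}
Put $\zeta=n^{-\eps/4}$ and $p_1=(1-\zeta)p$. We apply Theorem \ref{main} to $G_1=G_{n,p_1}$, with $\eps/5$ in place of $\eps$.

For (b) we use a theorem of Dudek, Frieze, Ruci\'nski and \v{S}ileikis \cite{DFRS}. If $\log n\ll d\ll n$, the random $d$-regular graph can be coupled so that \whp\ it contains a uniformly random graph with $(1-\gamma)nd/2$ edges, where $\gamma=O((d/n+(\log n)/d)^{1/3})$. Here $\gamma=o(\zeta)$, so \whp\ it contains $G_1$, and (b) follows.

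For (a), write $G=G_{n,p}=G_1\cup R$, putting each edge in $R$ with probability $\zeta$. Let $d=\Delta\lfloor\delta(G)/\Delta\rfloor$ and $f(v)=d_G(v)-d$. It suffices to find a subgraph of $R$ with degrees $f$, since its removal leaves a $d$-regular graph containing $G_1$.

Put $s=\sqrt{np}$ and $a=\zeta np$, so that $a\ge n^{\eps/4}s$. Let $W=\{v:d_{G_1}(v)\ge np_1\}$. Standard estimates on degrees show that \whp\ $\delta(G)\le np-2s$, $|W|\ge0.4n$, $f\le s\log n$ everywhere, and $f\ge s$ on $W$. By the Chernoff and union bounds, \whp\ $R$ has these properties:
\begin{enumerate}[{\bf (R1)}]
\item Every vertex has at least $a/3$ neighbors in $W$.
\item If $|B|\le n/100$, then $O(|B|(\log n)/a)$ vertices have at least $a/10$ neighbors in $B$.
\item Every set of at least $n/\log^2n$ vertices spans average degree at least $a/(2\log^2n)$, and any two disjoint such sets are joined by an edge.
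\end{enumerate}

The sum of the $f(v)$ is even. So by Tutte's $f$-factor theorem \cite{Tu}, it is enough to show that for all disjoint $S,T\subseteq[n]$,
\begin{equation}\label{tutte}
\sum_{v\in S}f(v)+\sum_{v\in T}\bigl(d_{R-S}(v)-f(v)\bigr)\ge c(R-S-T)-1,
\end{equation}
where $c(\cdot)$ counts components.

Let $B=(S\cup T)\cap W$. We claim that the right side is at most $|B|/2$. If $|B|>n/100$, this follows from (R3). Otherwise, by (R2), only $o(|B|)$ components contain a vertex with at least $a/10$ neighbors in $B$. Any other component has minimum degree above $a/10$ by (R1), and hence has more than $n/100$ vertices by (R2). By (R3) there is at most one such component. This proves the claim.

Let $T'$ be the set of $v\in T$ with $d_{R-S}(v)\le s\log n+1$. The left side of \eqref{tutte} is at least
\[s|S\cap W|+|T|-(s\log n+1)|T'|.\]
If $|S\cap W|\le n/100$, then $|T'|=O(|S\cap W|(\log n)/a)$ by (R1) and (R2). Otherwise we use $|T'|\le n/\log^2n$, which follows from (R3). In both cases the left side is at least $s|S\cap W|/2+|T|\ge|B|$. This proves \eqref{tutte}. \qed

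\end{document}
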